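\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}
\usepackage{enumerate}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\frob}{\mathrm{frob}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dlog}{\mathrm{dlog}\,}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
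\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qu}[thm]{Question}
\newenvironment{dem}{\noindent{\bf Proof.}}{\hfill$\square$\medskip}

\title{Varieties all of whose vector bundles lift to Witt vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over $\overline{\F}_p$. We ask whether every vector bundle on $X$ extends, after a Frobenius twist, to the scheme $\W_2(X)$ of Witt vectors of length two. For a surface of any Kodaira dimension, this holds exactly when all mod $p$ representations of $\pi_1(X)$ lift modulo $p^2$. It never holds in dimension at least four, nor in dimension three if $p$ is odd. Threefolds in characteristic two are an exception: if $X$ is Frobenius-split, every vector bundle lifts, without any twist. The reason is a universal identity satisfied by the obstruction class. The same identity shows that every mod $2$ Galois representation of a global field lifts modulo $4$, with no new ramification away from $2$ and $\infty$, and that every mod $2$ representation of a $3$-manifold group lifts modulo $4$.
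\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime, and let $X$ be an $\F_p$-scheme. A $\W_2$-bundle on $X$ is a vector bundle on the thickening $\W_2(X)$. In \cite{DFL}, De Clercq, Florence and Lucchini Arteche ask which vector bundles on $X$ lift to Witt vector bundles. They show that line bundles do. They also show that, for $2\le m\le n-2$, no Frobenius twist of the tautological bundle of $\Gr(m,n)$ lifts to a $\W_2$-bundle. These two results lead to

\begin{qu}\label{qu}
For which $X$ does \emph{every} vector bundle have a Frobenius twist that lifts to a $\W_2$-bundle?
\end{qu}

Say that such an $X$ has the \emph{lifting property}. Here is our answer.

\begin{thmA}
Let $X$ be a smooth projective variety of dimension $d$ over $k=\overline{\F}_p$.
\begin{enumerate}
\item If $d\le 1$, then $X$ has the lifting property.
\item If $d=2$, then $X$ has the lifting property if and only if every representation $\pi_1(X)\to\GL_n(k)$ lifts to $\GL_n(\W_2(k))$.
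\item If $d=3$, $p=2$ and $X$ is Frobenius-split, then every vector bundle on $X$ lifts to a $\W_2$-bundle.
\item If $d=3$ and $p$ is odd, or if $d\ge4$, then $X$ does not have the lifting property.
\end{enumerate}
\end{thmA}

Item (1) is clear, because the obstruction lies in a coherent $H^2$. Item (2) applies, for instance, to all simply connected surfaces. Item (4) says that the behaviour found in \cite{DFL} on Grassmannians occurs on every variety of large enough dimension.

Item (3) comes from an identity. Denote by $\ob(V)$ the obstruction to lifting $V$. We prove that, in characteristic two,
\[
\tr\bigl(\theta^{(1)}\circ\ob(V)\bigr)=0
\]
for every first-order deformation $\theta$ of $V$, possibly twisted by a line bundle. Whenever a duality of dimension three is available, this forces $\ob(V)$ to vanish. Global fields have such a duality, and we get the following.

\begin{thmB}
Let $F$ be a global field of characteristic $\neq2$. Let $S$ be a non-empty set of places of $F$, containing the archimedean places and those above $2$. Let $k$ be a finite field of characteristic $2$. Then every representation $G_{F,S}\to\GL_n(k)$ lifts to a representation $G_{F,S}\to\GL_n(\W_2(k))$.

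In particular, every mod $2$ representation of the absolute Galois group of $F$ lifts modulo $4$.
\end{thmB}

There is no hypothesis on $n$, on the image, or on the roots of unity in $F$. Lifting Galois representations modulo $p^2$ was studied by Khare \cite{Kh} in dimension two, by B\"ockle \cite{Bo} over local fields and for a large class of representations over global fields, and by Khare and Larsen \cite{KL} for Heisenberg representations. Conti, Demarche and Florence \cite{CDF} treat surface groups, as well as local fields with enough roots of unity. Over general fields, Merkurjev and Scavia \cite{MS} showed that lifts need not exist. A recent preprint of Scavia \cite{Sc} is devoted to the lifting problem over global fields. I have seen only part of its preliminary section, and I claim no priority for any part of Theorem B, or of the identity above, that it may contain.

Section \ref{sec ob} collects properties of the obstruction class, and Section \ref{sec id} proves the identity. Its starting point is the description of $\ob(V)$ as a $2$-extension, given in \cite[\S6.4]{DFL}. The remaining sections contain the following.
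\begin{itemize}
\item Section \ref{sec three} proves item (3). As a consequence, every coherent sheaf on $\P^3$ in characteristic two lifts modulo $4$.
\item Section \ref{sec rep} proves Theorem B and its analogue for $3$-manifolds.
\item Section \ref{sec surf} proves item (2). The point is that, on the perfection of a surface, the obstruction can only be detected by numerically flat algebras of endomorphisms.
\item Section \ref{sec neg} proves item (4), for singular varieties as well.
\end{itemize}
Two computations are postponed to Section \ref{sec comp}.

Two things are not done here. Question \ref{qu} remains open for threefolds in characteristic two that are not Frobenius-split. And our positive results concern Witt vectors of length two only.

\section{Conventions}

The letter $k$ denotes a perfect field of characteristic $p$. Varieties are integral. Representations of profinite groups are continuous, for the discrete topology on the coefficients. The $s$-th Frobenius twist of a module $V$ is denoted by $V^{(s)}$. A lift of a coherent sheaf to a flat $\W_2(k)$-scheme is required to be flat over $\W_2(k)$.

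\section{The obstruction class}\label{sec ob}

Let $X$ be a topological space, with a sheaf $\O$ of commutative $\F_p$-algebras. We need two cases: schemes, and CW-complexes with the constant sheaf $k$. A vector bundle (resp.\ a $\W_2$-bundle) is a locally free $\O$-module (resp.\ $\W_2(\O)$-module) of finite rank.

Let $V$ be a vector bundle. Lifts of $V$ to a $\W_2$-bundle exist locally, and any two are locally isomorphic. In a basis, the automorphisms of a lift are the matrices $1+\bigl((0,c_{ij})\bigr)$, where $(c_{ij})$ is a section of $\End(V^{(1)})$. The lifts thus form a gerbe banded by $\End(V^{(1)})$.

\begin{defi}
Denote the class of this gerbe by
\[\ob(V)\in H^2(X,\End(V^{(1)}))=\Ext^2(V^{(1)},V^{(1)}).\]
It vanishes if and only if $V$ lifts to a $\W_2$-bundle.
\end{defi}

\begin{lem}\label{formal}
The following hold.
\begin{enumerate}
\item Formation of $\ob(V)$ commutes with pull-backs and with direct sums.
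\item One has $\ob(V\otimes V')=\ob(V)\otimes1+1\otimes\ob(V')$, and $\tr(\ob(V))=0$.
\item Let $U\subset V$ be a sub-bundle. Let $\mathcal P\subset\End(V^{(1)})$ be the sheaf of endomorphisms preserving $U^{(1)}$. Then $\ob(V)$ comes from a class in $H^2(X,\mathcal P)$ which induces $\ob(U)$ and $\ob(V/U)$.
\item Let $g:X'\to X$ be a finite \'etale morphism of schemes, and let $V'$ be a vector bundle on $X'$. Then $\ob(g_*V')$ is the image of $\ob(V')$ under $g_*\End(V'^{(1)})\to\End((g_*V')^{(1)})$.
\end{enumerate}
\end{lem}

\begin{dem}
Each operation applies to local lifts, and so defines a morphism of gerbes. In (3), use the gerbe of lifts of the pair $(V,U)$. In (4), use that $\W_2(g)$ is finite \'etale. Finally $\tr(\ob(V))=\ob(\det V)$, which vanishes since line bundles have Teichm\"uller lifts \cite[\S4]{DFL}.
\end{dem}

Let $X$ be a smooth $k$-variety, and let $\sigma:\frob_*\O_X\to\O_X$ be a Frobenius splitting. The vectors $(0,b)$ with $\sigma(b)=0$ form an ideal of $\W_2(\O_X)$. It defines a closed subscheme $X(\sigma)\subset\W_2(X)$, which is a flat lift of $X$ over $\W_2(k)$; see \cite{Z}, and \cite[\S6.2]{DFL}. Item (1) of the next lemma is essentially in \cite[\S6.5]{DFL}.

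\begin{lem}\label{compare}
Let $V$ be a vector bundle on $X$.
\begin{enumerate}
\item For any flat lift $X_2$ of $X$, the obstruction to lifting $V^{(1)}$ to $X_2$ is $\ob(V)$.
\item The obstruction to lifting $V$ to $X(\sigma)$ is the image $\sigma(\ob(V))$ of $\ob(V)$ under
\[\frob_*\End(V^{(1)})=\End(V)\otimes\frob_*\O_X\xrightarrow{1\otimes\sigma}\End(V).\]
\end{enumerate}
\end{lem}

\begin{dem}
Extend the scalars of local lifts. For (1), do so along the ring homomorphism $\W_2(\O_X)\to\O_{X_2}$, $(a,b)\mapsto\tilde a^p+p\tilde b$. It induces Frobenius on $\O_X$, and the identity on the square-zero ideals. For (2), use $\W_2(\O_X)\to\O_{X(\sigma)}$, which induces the identity on $\O_X$, and $\sigma$ on the ideals.
\end{dem}

\section{An identity in characteristic two}\label{sec id}

In this section $p=2$, and $(X,\O)$ is any ringed space as above.

\subsection{Two extensions}
Let $V$ be an $\O$-module whose stalks are free of finite rank. There are natural exact sequences
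\begin{align*}
\alpha_V:&\quad 0\to V^{(1)}\xrightarrow{v\mapsto v^2}\Sym^2V\to\Lambda^2V\to0,\\
\beta_V:&\quad 0\to\Lambda^2V\to\Gamma^2V\xrightarrow{\ \pi_V\ }V^{(1)}\to0,
\end{align*}
where $\pi_V(\gamma_2(v))=v\otimes1$. View them as arrows $\Lambda^2V\to V^{(1)}[1]$ and $V^{(1)}\to\Lambda^2V[1]$ in the derived category. The class $\alpha_V$ also plays a central role in Petrov's work \cite{Pe} on the de Rham complex.

For schemes, the next proposition is in \cite[\S6.4]{DFL}. We give a proof that works on any ringed space.

\begin{prop}\label{twoext}
If $V$ is a vector bundle, then $\ob(V)=\alpha_V\circ\beta_V$.
\end{prop}

\begin{dem}
Consider the local extensions $0\to\Sym^2V\to E\to V^{(1)}\to0$, equipped with an identification of their pushforward by $\Sym^2V\to\Lambda^2V$ with $\beta_V$. They form a gerbe banded by $\End(V^{(1)})$, whose class is $\alpha_V\circ\beta_V$. It suffices to map the gerbe of lifts of $V$ to this one, by a functor inducing the identity on bands.

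Let $V_2$ be a local lift of $V$, and write $v\mapsto\bar v$ for the reduction. Let $E$ be the $\O$-module generated by $\Sym^2V$ and by symbols $\langle v\rangle$, for $v\in V_2$, subject to
\[
\langle v+w\rangle=\langle v\rangle+\langle w\rangle+\bar v\bar w,\qquad
\langle(a_0,a_1)v\rangle=a_0^2\langle v\rangle+a_1\bar v^2 .
\]
If $(e_i)$ is a basis of $V_2$, these relations give
\begin{equation}\label{symbol}
\Bigl\langle\sum_i(x_i,y_i)e_i\Bigr\rangle=\sum_ix_i^2\langle e_i\rangle+\sum_iy_i\bar e_i^2+\sum_{i<j}x_ix_j\bar e_i\bar e_j .
\end{equation}
Conversely, the right side of \eqref{symbol} satisfies both relations. Indeed, the sum and the product of $(a_0,a_1)$ and $(b_0,b_1)$ in $\W_2$ are
\[(a_0+b_0,\ a_1+b_1+a_0b_0)\quad\text{and}\quad(a_0b_0,\ a_0^2b_1+a_1b_0^2).\]
Hence $E=\Sym^2V\oplus\bigoplus_i\O\langle e_i\rangle$. The assignment $\langle v\rangle\mapsto\gamma_2(\bar v)$ identifies $E/V^{(1)}$ with $\Gamma^2V$, so $E$ is an extension of the required kind. By \eqref{symbol}, the automorphism $1+((0,c_{ij}))$ of $V_2$ sends $\langle e_j\rangle$ to $\langle e_j\rangle+\sum_ic_{ij}\bar e_i^2$. The functor $V_2\mapsto E$ thus induces the identity on bands.
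\end{dem}

\begin{lem}\label{koszul}
Let $\theta:0\to A\to U\to B\to0$ be an extension of $\O$-modules whose stalks are free of finite rank. Then
\[\beta_A\circ\theta^{(1)}\circ\alpha_B=0\in\Ext^3(\Lambda^2B,\Lambda^2A).\]
\end{lem}

\begin{dem}
There is a commutative diagram
\[
\xymatrix{
0\ar[r]&\Gamma^2A\ar[r]\ar[d]^{\pi_A}&\Gamma^2U\ar[r]\ar[d]^{\pi_U}&U\otimes B\ar[r]\ar[d]&\Lambda^2B\ar[r]\ar@{=}[d]&0\\
0\ar[r]&A^{(1)}\ar[r]&U^{(1)}\ar[r]&\Sym^2B\ar[r]&\Lambda^2B\ar[r]&0 .}
\]
The upper middle arrow sends $\gamma_2(u)$ to $u\otimes\bar u$, and the third vertical arrow is multiplication. The upper row is exact. To see this on a stalk, write $U=A\oplus B$ and use the exact sequence $0\to\Gamma^2B\to B\otimes B\to\Lambda^2B\to0$. The lower row represents $\theta^{(1)}\circ\alpha_B$. This class therefore factors through $\pi_A$, and $\beta_A\circ\pi_A=0$.
\end{dem}

\subsection{The identity}
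Let $L$ be an $\O$-module whose stalks are free of rank at most one. Then $L^{(1)}=L^{\otimes2}$. A class $\theta\in H^1(X,\End(V)\otimes L)$ is an extension of $V$ by $V\otimes L$. Its Frobenius twist is a class $\theta^{(1)}\in H^1(X,\End(V^{(1)})\otimes L^{\otimes2})$.

\begin{thm}\label{identity}
For every vector bundle $V$ and every $\theta\in H^1(X,\End(V)\otimes L)$,
\[\tr\bigl(\theta^{(1)}\circ\ob(V)\bigr)=0\in H^3(X,L^{\otimes2}).\]
\end{thm}

\begin{dem}
The extension $\beta_{V\otimes L}$ is $\beta_V\otimes L^{\otimes 2}$. By Proposition \ref{twoext} and cyclicity of the trace,
\[\tr\bigl(\theta^{(1)}\circ\ob(V)\bigr)=\tr\bigl(\theta^{(1)}\circ\alpha_V\circ\beta_V\bigr)=\tr\bigl(\beta_{V\otimes L}\circ\theta^{(1)}\circ\alpha_V\bigr).\]
The last composite vanishes by Lemma \ref{koszul}.
\end{dem}

\section{Lifting vector bundles on Frobenius-split threefolds}\label{sec three}

\begin{thm}\label{threefolds}
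Assume that $p=2$. Let $X$ be a smooth projective threefold over $k$, with a Frobenius splitting $\sigma$. Then every vector bundle on $X$ lifts to $X(\sigma)$, and also lifts to a $\W_2$-bundle.
\end{thm}

\begin{dem}
Let $V$ be a vector bundle, and let $\theta\in H^1(X,\End(V)\otimes\omega_X)$. The splitting induces a map $\sigma:\frob_*(\omega_X^{\otimes2})\to\omega_X$. By the projection formula and Theorem \ref{identity},
\[\tr\bigl(\theta\circ\sigma(\ob(V))\bigr)=\sigma\Bigl(\tr\bigl(\theta^{(1)}\circ\ob(V)\bigr)\Bigr)=0\in H^3(X,\omega_X).\]
Serre duality gives $\sigma(\ob(V))=0$. So $V$ lifts to $X(\sigma)$, by Lemma \ref{compare}(2).

Now apply this conclusion to $V^{(1)}$. By Lemma \ref{compare}(1), it says that $\ob(V)=0$.
\end{dem}

\begin{rem}
The bound on the dimension is sharp. Indeed, $\Gr(2,4)$ is a Frobenius-split fourfold, and its tautological bundle does not lift to a $\W_2$-bundle \cite[Theorem 7.1]{DFL}.
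\end{rem}

The next lemma holds for every $p$. It is used again in Section \ref{sec neg}.

\begin{lem}\label{syzygy}
Let $n\ge3$. If every vector bundle on $\P^n_k$ lifts to $\P^n_{\W_2(k)}$, then so does every coherent sheaf.
\end{lem}

\begin{dem}
Let $\mathcal F$ be a coherent sheaf. For $m\gg0$, there is an exact sequence $0\to K\to P\to\mathcal F\to0$ with $P=\O(-m)^N$. Since $n\geq 3$, Serre duality and Serre vanishing give $\Ext^2(\mathcal F,P)=0$. As $\Ext^1(P,P)=0$, we get $\Ext^1(K,P)=0$. So if $K$ lifts, the arrow $K\to P$ lifts too, and its cokernel is a flat lift of $\mathcal F$. Conclude by induction on the local projective dimension.
\end{dem}

Every lift of $\P^n_k$ is isomorphic to $\P^n_{\W_2(k)}$. Hence:

\begin{coro}
If $p=2$, every coherent sheaf on $\P^3_k$ lifts to $\P^3_{\W_2(k)}$.
\end{coro}

\section{Application: lifting mod \texorpdfstring{$2$}{2} representations}\label{sec rep}

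In this section $p=2$. On a connected CW-complex with $\O=k$, vector bundles are representations of the fundamental group. Lifting to a $\W_2$-bundle means lifting the representation to $\GL_n(\W_2(k))$.

\begin{lem}\label{pairs}
Let $Z$ be a subcomplex of a CW-complex $X$, and let $V$ be a local system of $k$-vector spaces on $X$. For every $\eta\in H^1(X,Z;\End(V^{(1)}))$,
\[\tr(\eta\cup\ob(V))=0\in H^3(X,Z;k).\]
\end{lem}

\begin{dem}
Let $j$ be the inclusion of $X\setminus Z$. Apply Theorem \ref{identity} to $L=j_!k$, for which $L^{\otimes2}=L$. Since $k$ is perfect, squaring the entries of a matrix is an isomorphism of abelian sheaves $\End(V)\to\End(V^{(1)})$. So $\eta$ is of the form $\theta^{(1)}$.
\end{dem}

\begin{thm}\label{manifolds}
Let $M$ be a compact connected $3$-manifold, possibly non-orientable or with boundary. Every representation $\pi_1(M)\to\GL_n(k)$ lifts to $\GL_n(\W_2(k))$.
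\end{thm}

\begin{dem}
In characteristic two, Poincar\'e--Lefschetz duality needs no orientation. It says that the trace pairing between $H^1(M,\partial M;\End(V^{(1)}))$ and $H^2(M,\End(V^{(1)}))$ is perfect. Apply Lemma \ref{pairs}.
\end{dem}

For instance, three commuting invertible matrices over $\F_2$ always lift to commuting matrices over $\Z/4$. Theorem \ref{manifolds} has no analogue for $p\ge5$: a unipotent Jordan block of size two gives a representation of $\Z/p$, the fundamental group of a lens space, that does not lift modulo $p^2$.

\subsection{Proof of Theorem B}
A representation is ramified at finitely many places, so we may assume that $S$ is finite. Put $G=G_{F,S}$, and let $G_v$ be the absolute Galois group of $F_v$. For a finite $G$-module $M$, let $H^*_c(G,M)$ be the cohomology of the complex
\[\mathrm{Cone}\Bigl(C^\bullet(G,M)\to\bigoplus_{v\in S}C^\bullet(G_v,M)\Bigr)[-1].\]
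Define $\widehat H^*_c(G,M)$ in the same way, with Tate cochains at the archimedean places. We use Poitou--Tate duality in the following form (see \cite[\S\S5.4, 5.7]{Ne}, or \cite[II.2.9, II.3.3]{Mi}). If $2M=0$, then cup-product is a perfect pairing
\begin{equation}\label{PT}
\widehat H^1_c(G,\Hom(M,\mu_2))\times H^2(G,M)\to\widehat H^3_c(G,\mu_2)=\Z/2 .
\end{equation}
The natural map $H^*_c\to\widehat H^*_c$ commutes with cup-product by $H^*(G,\cdot)$. It is onto in degree one, by the five lemma: at an archimedean place, $H^0\to\widehat H^0$ is onto and $H^1=\widehat H^1$.

Let $V$ be a representation of $G$ over $k$, and put $M=\End(V^{(1)})$. The obstruction to lifting $V$ is a class $\ob(V)\in H^2(G,M)$. It is inflated from any finite quotient $\Gamma$ of $G$ through which $V$ factors, where it is the class of Section \ref{sec ob} for the space $B\Gamma$.

Let $\eta\in H^1_c(G,M)$. A cocycle representing $\eta$ comes from such a quotient $\Gamma$, and from finite quotients $\Gamma_v$ of the $G_v$, mapping to $\Gamma$. So $\eta$ comes from $H^1(X,Z;M)$, where $Z=\coprod_vB\Gamma_v$ and $X$ is the mapping cylinder of $Z\to B\Gamma$. By Lemma \ref{pairs},
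\[\tr(\eta\cup\ob(V))=0\in H^3_c(G,k).\]
Now $\mu_2=\F_2$, and the form $(x,y)\mapsto\mathrm{Tr}_{k/\F_2}\tr(xy)$ identifies $M$ with $\Hom(M,\mu_2)$. Thus $\ob(V)$ lies in the kernel of the perfect pairing \eqref{PT}, and vanishes. For the last assertion of the theorem, take for $S$ the set of all places. \hfill$\square$

\section{Surfaces with the lifting property}\label{sec surf}

In this section, $k=\overline{\F}_p$ and $p$ is arbitrary. Surfaces are smooth and projective.

\begin{thm}\label{surfaces}
For a surface $X$, the following are equivalent.
\begin{enumerate}[(a)]
\item $X$ has the lifting property.
\item Every representation $\pi_1(X)\to\GL_n(k)$ lifts to $\GL_n(\W_2(k))$.
\end{enumerate}
\end{thm}

\subsection{Passing to the perfection}
Put $X_e=(|X|,\O_X^{1/p^e})$. This is a surface over $k$, finite and flat over $X$. Raising to the power $p^e$ identifies the scheme $X_e$ with $X$, and the pull-back of $V$ with $V^{(e)}$. We omit such pull-backs from the notation. Replacing $X$ by $X_e$ thus amounts to twisting all bundles by Frobenius.

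Let $X_\infty=\varprojlim X_e$, with generic point $\xi$. Its function field $K$ is perfect. View $\ob(V)$ as an element of $H^2(X_1,\End(V))$, and denote its image by
\[o(V)\in H^2(X_\infty,\End(V))=\varinjlim H^2(X_e,\End(V)).\]
Then $o(V)=0$ if and only if some Frobenius twist of $V$ lifts to a $\W_2$-bundle.

A representation $\rho$ of $\pi_1(X)$ over $k$ defines a vector bundle $V_\rho$. The bundles so obtained are exactly those trivialized by a finite \'etale cover.

\begin{lem}\label{flatlift}
One has $o(V_\rho)=0$ if and only if $\rho$ lifts to $\W_2(k)$.
\end{lem}

\begin{dem}
Compute both obstructions on the \'etale site, using the matrices of $\rho$ as transition functions. One finds that $o(V_\rho)$ is the image of the obstruction to lifting $\rho$ under
\[H^2(\pi_1(X),\End(\rho))\to H^2_{\text{\'et}}(X,\End(\rho))\to H^2(X_\infty,\End(V_\rho)).\]
The first arrow is injective, because the universal cover has no $H^1$. The second is bijective. Indeed, let $Y\to X$ be a Galois cover trivializing $\rho$. By Artin--Schreier theory, $H^i_{\text{\'et}}(Y,\F_p)\otimes k$ is the part of $H^i(Y,\O_Y)$ on which Frobenius is bijective, which is $H^i(Y_\infty,\O)$. Conclude with the Hochschild--Serre spectral sequence.
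\end{dem}

This proves (a)$\Rightarrow$(b). It also shows that (b) passes to any connected finite \'etale cover $g:X'\to X$. Indeed, if $P$ is \'etale trivializable on $X'$, then so is $g_*P$ on $X$, and $P$ is a direct summand of $g^*g_*P$. Property (b) passes to the $X_e$ and to blow-ups as well, since these have the same fundamental group as $X$.

\subsection{The algebra of almost endomorphisms}
Fix a very ample line bundle $H$ on $X$. Denote by $H^{1/p^m}$ the line bundle on $X_m$ that corresponds to $H$ under $X_m\simeq X$.

\begin{defi}
Let $E$ be a vector bundle on $X$. Let $E^\flat_m\subset E_\xi$ be the $K$-subspace spanned by the images of all morphisms $H^{-1/p^m}\to E$ over $X_\infty$. These subspaces decrease with $m$. Denote their stable value by $E^\flat$. Put $\A(V)=\End(V)^\flat$.
\end{defi}

\begin{lem}\label{almost}
Let $V$ be a vector bundle on $X$.
\begin{enumerate}
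\item $\A(V)$ is a unital subalgebra of $\End(V)_\xi$.
\item If $\pi:Y\to X$ is a birational morphism of surfaces, then $\A(\pi^*V)\subset\A(V)$, for any choice of a very ample bundle $H_Y$.
\item Let $\lambda$ be a linear form on $H^2(X_\infty,\End(V))$. For each $e$, there is a section $\theta_e\in H^0(X_e,\End(V)\otimes\omega_{X_e})$ such that
\[\lambda(c)=\int_{X_e}\tr(\theta_e\circ c)\quad\text{for all }c\in H^2(X_e,\End(V)).\]
For $e\gg0$, the generic value of $\theta_e$ lies in $\A(V)\otimes\omega_{X_e}$.
\end{enumerate}
\end{lem}

\begin{dem}
If $0\le a\le b$ are in $\Z[1/p]$, then $H^a$ embeds in $H^b$. Item (1) follows, using $2/p^{m+1}\le1/p^m$. For (2), use that $H_Y$ embeds in $\pi^*H^N$ for some $N$, and that $\pi_*\O_Y=\O_X$. The existence of $\theta_e$ is Serre duality. Finally, choose $N$ such that $\omega_X$ embeds in $H^N$. Then $\omega_{X_e}$ embeds in $H^{N/p^e}$, hence in any given $H^{1/p^m}$ for $e\gg0$.
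\end{dem}

Slopes are taken with respect to $H$. A sheaf is \emph{strongly semistable} if all its Frobenius twists are semistable. A bundle is \emph{numerically flat} if its pull-back to every smooth projective curve is semistable of degree zero. We use three known facts.
\begin{enumerate}[(F1)]
\item Every torsion-free sheaf has a Frobenius twist whose Harder--Narasimhan quotients are strongly semistable \cite[Theorem 2.7]{La}.
\item Tensor products of strongly semistable bundles are strongly semistable \cite[Theorem 6.1]{La}.
\item Over $\overline\F_p$, a numerically flat bundle has a Frobenius twist that is trivialized by a finite \'etale cover \cite[Theorem 2.2]{DW}.
\end{enumerate}
The next proposition is proved in Section \ref{sec comp}. It resembles the flatness criterion of H\"oring and Peternell \cite{HP} for pseudo-effective sheaves in characteristic zero.

\begin{prop}\label{flat}
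Let $E$ be a strongly semistable bundle of degree zero on $X$. Choose $e$ such that $E^\flat$ is defined over the function field of $X_e$. Then the saturated subsheaf $N$ of $E|_{X_e}$ with generic fibre $E^\flat$ is a numerically flat vector bundle.
\end{prop}

\subsection{Proof of \texorpdfstring{(b)$\Rightarrow$(a)}{(b) implies (a)}}
We prove that $o(V)=0$ by induction on the rank of $V$, for all surfaces satisfying (b) at once. Line bundles lift. Put $\A=\A(V)$.

\medskip\noindent\emph{First case: the $\A$-module $V_\xi$ is not simple.}
Choose a proper non-zero submodule. After replacing $X$ by some $X_e$, it is defined over the function field of $X$. After a sequence of blow-ups, it is the generic fibre of a sub-bundle $U\subset V$. Blow-ups do not change $H^2(X_\infty,\End(V))$. By Lemma \ref{almost}(2), $U_\xi$ is still stable under $\A(V)$.

Let $\lambda$ be a linear form on $H^2(X_\infty,\End(V))$. By induction, $o(U)$ and $o(V/U)$ vanish. Take $e$ so large that $\ob(U)$ and $\ob(V/U)$ vanish on $X_e$, and that $\theta_e$ preserves $U$. By Lemma \ref{formal}(3), $\ob(V)$ then comes from $H^2(X_e,\Hom(V/U,U))$. The trace pairing between $\Hom(V/U,U)$ and endomorphisms preserving $U$ is zero. Hence $\lambda(o(V))=0$ for all $\lambda$, so $o(V)=0$.

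\medskip\noindent\emph{Second case: the $\A$-module $V_\xi$ is simple.}
Then $V$ is strongly semistable. Otherwise, take a twist as in (F1), and let $U$ be the first step of its Harder--Narasimhan filtration. For large $m$, slopes forbid non-zero maps $U\otimes H^{-1/p^m}\to V/U$ over $X_\infty$. So $U_\xi$ would be stable under $\A$.

By (F2), Proposition \ref{flat} applies to $\End(V)$. Replace $X$ by some $X_e$, and use (F3). We get a saturated sheaf of subalgebras $N\subset\End(V)$ with generic fibre $\A$, which becomes a trivial bundle on a Galois \'etale cover $Y\to X$. Let $\Gamma$ be the Galois group. The pull-back of $N$ is $A\otimes_k\O_Y$, where $A$ is a finite-dimensional $k$-algebra with an action of $\Gamma$. The algebra $\A$ has a faithful simple module, so it is simple. It is separable, since $K$ is perfect. Hence $A$ is semisimple.

Let $\lambda$ be a linear form. For $e\gg0$, $\theta_e$ is a section of $N\otimes\omega_{X_e}$. It is thus enough to prove the following.
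\begin{quote}
$(*)$ For $e\gg0$ and all $\theta\in H^0(X_e,N\otimes\omega_{X_e})$, one has $\int\tr(\theta\circ\ob(V))=0$.
\end{quote}
Pulling back to an \'etale cover multiplies this integral by the degree. Replacing $X$ by the quotient of $Y$ by a $p$-Sylow subgroup, we may assume in $(*)$ that $\Gamma$ is a $p$-group.

The centre of $N$ is $g_*\O_{X'}$, for a finite \'etale $g:X'\to X$. Its connected components are the $Y/\Gamma_i$, where $\Gamma_i$ is the stabilizer of a simple factor $A_i$ of $A$. Write $V=g_*V'$ and $N=g_*N'$. By Lemma \ref{formal}(4), the integral in $(*)$ is the sum of the corresponding integrals for $V'$ over these components. They satisfy (b), so we may assume that $A$ is a matrix algebra.

The action of $\Gamma$ on $A$ is then a projective representation. As $\Gamma$ is a $p$-group, $H^2(\Gamma,k^\times)=0$, so it comes from a linear representation $\rho$. Thus $N=\End(V_\rho)$, and $V=V_\rho\otimes M$ for the vector bundle $M=\Hom_N(V_\rho,V)$. By Lemma \ref{formal}(2),
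\[\tr(\theta\circ\ob(V))=\mathrm{rk}(M)\,\tr(\theta\circ\ob(V_\rho))+\tr(\theta)\,\tr(\ob(M)),\]
and the last term is zero. By (b) and Lemma \ref{flatlift}, $\ob(V_\rho)$ vanishes on $X_e$ for $e\gg0$. This proves $(*)$, and the theorem. \hfill$\square$

\section{Varieties without the lifting property}\label{sec neg}

In this section, $k$ is algebraically closed.

\begin{thm}\label{negative}
Let $X$ be a projective variety of dimension $n$, possibly singular. Assume that $n\ge4$, or that $n=3$ and $p$ is odd. Then there is a vector bundle on $X$, no Frobenius twist of which lifts to a $\W_2$-bundle.
\end{thm}

\begin{lem}\label{badsheaf}
For such $n$ and $p$, some coherent sheaf on $\P^n_k$ does not lift to $\P^n_{\W_2(k)}$.
\end{lem}

\begin{dem}
Suppose first that $n=3$. Proposition \ref{fermat} below provides a smooth surface $i:S\hookrightarrow\P^3$ and a line bundle $L$ on $S$, which lifts to no flat lift of $S$. A flat lift of $i_*L$ would be locally cyclic. It would therefore be a line bundle on a flat lift of $S$. So $i_*L$ does not lift.

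Suppose now that $n\ge4$. We encode a non-liftable configuration in a multigraded module, in the spirit of \cite{Pa} and \cite{AZ}. Let $U_1,\dots,U_N$ be the lines, and $T_1,\dots,T_N$ the planes, of $k^3$ that are defined over $\F_p$. In $\Z^2$, put $a_i=(i,N+1-i)$ and $t=(N+1,N+1)$. Let $R=k[x_1,\dots,x_n]$, graded by $\Z^n\supset\Z^2\times\Z^2$. Let $M\subset k^3\otimes R$ be the graded submodule generated by
\[k^3x^{(t,t)},\qquad U_ix^{(a_i,t)},\qquad T_jx^{(t,a_j)},\qquad U_ix^{(a_i,a_j)}\ \text{ for }U_i\subset T_j .\]
The $a_i$ are pairwise incomparable. So the components of $M$ in these degrees are $k^3$, $U_i$, $T_j$ and $U_i$, respectively.

Assume that $M$ lifts to $\W_2(k)[x_1,\dots,x_n]$. The obstruction class in $\Ext^2_R(M,M)$ can be computed from a graded free resolution. It has degree zero, and it is also the obstruction to a graded lift. So $M$ has a graded lift. Its components give lifts of the $U_i$ and $T_j$ to direct summands of $\W_2(k)^3$, preserving all the inclusions $U_i\subset T_j$. In other words, the points and lines of $\P^2(\F_p)$ lift to $\P^2_{\W_2(k)}$, together with their incidences.

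Choose coordinates in which $(1:0:0)$, $(0:1:0)$, $(0:0:1)$ and $(1:1:1)$ lift to the points with the same coordinates. The same then holds for any point or line obtained from these by joining two distinct points, or intersecting two distinct lines. This applies to $(1:1:0)$, and to the lines $y=z$ and $y=0$. Joining $(m:0:1)$ to $(1:1:0)$ and intersecting with $y=z$ gives $(m+1:1:1)$. Joining this point to $(0:1:0)$ and intersecting with $y=0$ gives $(m+1:0:1)$. After $p$ steps, we find that $(p:0:1)=(0:0:1)$ over $\W_2(k)$, which is absurd. So $M$ does not lift, and neither does any coherent extension of $M$ to $\P^n$.
\end{dem}

\noindent{\bf Proof of Theorem \ref{negative}.}
By Lemmas \ref{syzygy} and \ref{badsheaf}, some vector bundle $V$ on $\P^n$ does not lift to $\P^n_{\W_2(k)}$. The space $\P^n$ is Frobenius-split, so Lemma \ref{compare}(2) gives $\ob(V)\ne0$.

Let $f:X\to\P^n$ be a finite surjective morphism of schemes. We recall why $\O\to f_*\O_X$ splits. For some $m\geq 0$, there is a linear map $\phi:f_*\O_X\to\O(m)$ with $\phi(1)\neq0$. For $p^e>m$, extracting the coefficient of a monomial of $\phi(1)$ gives a linear map $\psi:\frob^e_*\O(m)\to\O$ with $\psi(\phi(1))=1$. Then $x\mapsto\psi(\phi(x^{p^e}))$ is a retraction.

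Hence $f^*$ is injective on $H^2(\P^n,\End(V^{(1)}))$, and $\ob(f^*V)\ne0$. Fix one such $f$, given by Noether normalization. Applying the above to $f\circ\frob^s$, we see that no twist $(f^*V)^{(s)}$ lifts. \hfill$\square$

\medskip
Theorems \ref{threefolds}, \ref{surfaces} and \ref{negative} together prove Theorem A.

\section{Two computations}\label{sec comp}

\subsection{Proof of Proposition \ref{flat}}
We may assume that $e=0$ and $N\ne0$. The sheaf $N$ is reflexive on a smooth surface, hence locally free. Let $r$ be its rank. By flatness, $N$ stays saturated in $E$ over every $X_f$.

Take $m$ large, and put $\epsilon=p^{-m}$. By definition of $E^\flat$, over some $X_f$ there is an injection
\[u:(H^{-\epsilon})^{\oplus r}\to N .\]
The $p^f$-th power of $\det u$ is defined over $X$. Let $D$ be its divisor, divided by $p^f$. This is an effective $\Q$-divisor of class $c_1(N)+r\epsilon H$. Letting $m$ grow, we see that $c_1(N)$ is pseudo-effective. By semistability of $E$, we have $c_1(N)\cdot H\le0$. So $c_1(N)$ is numerically trivial, and $D\equiv r\epsilon H$.

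Let $C\subset X$ be an integral curve. Choose a sequence of blow-ups $\pi:Y\to X$ such that the strict transform $C'$ is smooth. Separable covers of curves preserve semistability. So it suffices to show that the degree zero bundle $N|_{C'}$ is strongly semistable.

Assume it is not. By (F1), after a Frobenius twist of the whole situation, $N|_{C'}$ has a strongly semistable quotient bundle $Q$ of negative slope. Let $a$ be the coefficient of $C'$ in $\pi^*D$. If $H_Y$ is ample on $Y$, then
\[0\le a\le r\epsilon\,\frac{\pi^*H\cdot H_Y}{C'\cdot H_Y}.\]
So $a$ tends to $0$ with $\epsilon$, and we may assume that $a<1$. Let $t$ be a local equation of $C'$. At the generic point of $C'$ in $Y_f$, $\det u$ is a unit times $t^a$. So the image of $u$ contains $t^aN$ there.

Let $\widetilde Q$ be the pull-back of $Q$ to the thick curve $C'\times_YY_f$. It is filtered by the subsheaves $t^b\widetilde Q$, for $b\in p^{-f}\Z\cap[0,1)$. The graded pieces are the bundles $Q\otimes\O(-bC')$ on the reduced curve $C'_f$. The image of
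\[(H^{-\epsilon})^{\oplus r}\xrightarrow{u}N\to\widetilde Q\]
generically contains $t^a\widetilde Q\neq0$. Hence the largest $b$ for which this image lies in $t^b\widetilde Q$ is at most $a$. For this $b$, we get a non-zero map $H^{-\epsilon}\to Q\otimes\O(-bC')$ on $C'_f$. Its target is semistable. Comparing slopes, and dividing by $p^f$, gives
\[-\epsilon\,(H\cdot C)\le\mu(Q)-b\,(C'\cdot C').\]
Letting $\epsilon$ tend to $0$ yields $\mu(Q)\ge0$, a contradiction. \hfill$\square$

\subsection{A line bundle on a Fermat surface}
Assume that $k$ is algebraically closed. The next statement is modelled on Ogus's study of superspecial K3 surfaces \cite{Og}.

\begin{prop}\label{fermat}
Let $p$ be odd, and put $d=p+1$. On the surface $S\subset\P^3_k$ given by $x_0^d+x_1^d+x_2^d+x_3^d=0$, there is a line bundle that lifts to no flat lift of $S$ over $\W_2(k)$.
\end{prop}

\begin{dem}
We first find a line bundle $L$ which is not a $p$-th power, and whose Chern class in $H^1(S,\Omega^1_S)$ vanishes.

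The group $G=\mu_d^4$ has order prime to $p$, and acts on the Fermat surface over $\W(k)$. The Hodge cohomology of a smooth hypersurface is free and commutes with base change \cite{De}. So the characters of $G$ in the \'etale and Hodge cohomology of $S$ are the same as in characteristic zero. The non-trivial ones in $H^2$ are the $(a_0,\dots,a_3)$ with $0<a_i<d$ and $d\mid\sum a_i$. Those in $H^1(S,\Omega^1_S)$ have $\sum a_i=2d$.

Put $\chi=(1,1,1,d-3)$. Then $\chi^p=\chi^{-1}$, and neither $\chi$ nor $\chi^{-1}$ occurs in $H^1(S,\Omega^1_S)$. The Picard number of $S$ equals its second Betti number \cite{SK}. So $\chi$ occurs in $\Pic(S)\otimes\overline\Q$, hence in $\Pic(S)\otimes k$. The isotypic component of $\Pic(S)/p$ attached to $\{\chi,\chi^{-1}\}$ is therefore non-zero, and killed by the Chern class. Take for $L$ a lift of a non-zero element of it.

Assume that $(S,L)$ lifts. We compute as in \cite{DI}. On an affine cover of the lift, choose lifts $\phi_i$ of Frobenius, and a cocycle $(\tilde g_{ij})$ defining the lift of $L$. Define $p$-linear maps on $1$-forms by
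\[\zeta_i(db)=\frac{d\phi_i(\tilde b)}p,\qquad h_{ij}(db)=\frac{\phi_j(\tilde b)-\phi_i(\tilde b)}p .\]
Then $\zeta_i$ takes values in closed forms, $\zeta_j-\zeta_i=d\circ h_{ij}$, and $h_{ij}+h_{jl}=h_{il}$. Write $\phi_i(\tilde g_{ij})=\tilde g_{ij}^{\,p}(1+pu_{ij})$. Then
\[\zeta_i(\dlog g_{ij})=\dlog g_{ij}+du_{ij},\qquad u_{ij}+u_{jl}-u_{il}=h_{ij}(\dlog g_{jl}).\]

By the choice of $L$, there are $1$-forms $\omega_i$ with $\dlog g_{ij}=\omega_j-\omega_i$. The formulas above show that $v_{ij}=u_{ij}+h_{ij}(\omega_j)$ is a cocycle, and that
\[\zeta_j(\omega_j)-\zeta_i(\omega_i)=\dlog g_{ij}+dv_{ij}.\]
As $H^1(S,\O_S)=0$, we can write $v_{ij}=w_j-w_i$. The closed forms $\eta_i=\zeta_i(\omega_i)-dw_i$ then satisfy $\eta_j-\eta_i=\dlog g_{ij}$.

Let $\mathrm C$ be the Cartier operator. The forms $\mathrm C(\eta_i)-\eta_i$ glue to a global $1$-form, which vanishes since $H^0(S,\Omega^1_S)=0$. After refining the cover, we thus have $\eta_i=\dlog f_i$ for some units $f_i$. Then $g_{ij}f_i/f_j$ is a $p$-th power. So $L$ is a $p$-th power, a contradiction.
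\end{dem}

\end{document}
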